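\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inj}{inj}
\newtheorem{theo}{{\sc Theorem}}
\newtheorem{lem}{{\sc Lemma}}[section]
\newtheorem{defn}[lem]{{\sc Definition}}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\title[Scarring and the critical $L^p$ bound]{Scarring, stability and the critical $L^p$ bound for eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the $L^p$ norms, $2<p\le\infty$, of a sequence of Laplace eigenfunctions in terms of its defect measure. Above the critical exponent $p_c=\frac{2(n+1)}{n-1}$ the bound has the optimal constant: on the sphere it is attained for every invariant measure. At $p_c$, maximal growth forces the measure either to have a zonal component or to charge a closed geodesic of one of two types, which we call stable and focal. Every such geodesic carries quasimodes of maximal growth. The proof uses a Kakeya--Nikodym criterion at the critical exponent, valid on every closed manifold.
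\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed Riemannian manifold of dimension $n\ge2$. Put $d=n-1$ and $P=\sqrt{-\Delta_g}$. We call $\{u_j\}$ a \emph{narrow sequence} if
\[
u_j=1_{[\lambda_j-\e_j,\lambda_j+\e_j]}(P)u_j,\qquad \|u_j\|_2=1,\qquad \lambda_j\to\infty,\quad \e_j\to0 .
\]
The main examples are sequences of eigenfunctions. Sogge \cite{So88} proved that
\begin{equation}\label{e:sogge}
\|u_j\|_p\le C\lambda_j^{\delta(p)},\qquad
\delta(p)=\begin{cases}\frac d2(\frac12-\frac1p),&2\le p\le p_c,\\ \frac d2-\frac np,&p_c\le p\le\infty,\end{cases}
\qquad p_c=\frac{2(n+1)}{n-1}.
\end{equation}
The sequence has \emph{maximal $L^p$ growth} if $\limsup\lambda_j^{-\delta(p)}\|u_j\|_p>0$. Maximal growth for any one $p>2$ implies maximal growth for $p_c$, so $p_c$ is the exponent at which \eqref{e:sogge} is hardest to improve.

After passing to a subsequence, $\{u_j\}$ has a defect measure $\mu$, a probability measure on $S^*M$ invariant under the unit speed geodesic flow $G_t$ \cite[Chapter 5]{Zw}. For $0<\tau<\inj M$, the map $(t,\omega)\mapsto G_t\omega$ identifies $[-\tau,\tau]\times S^*_xM$ with the flow out $\Lambda_{x,\tau}$. By invariance,
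\[
\mu|_{\Lambda_{x,\tau}}=dt\otimes\nu_x,\qquad \nu_x=f_x\,d\omega+\nu_x^{\rm sing},
\]
where $d\omega$ is surface measure on $S_x^*M\cong S^{d}$ and $\nu_x^{\rm sing}\perp d\omega$. Galkowski and Toth \cite{GT} call a sequence \emph{admissible} if for each $x$, and some $\tau$, the support of $\mu|_{\Lambda_{x,\tau}}$ has zero $n$-dimensional measure. They prove that admissible sequences satisfy $\|u_j\|_\infty=o(\lambda_j^{d/2})$. Galkowski \cite{Ga} weakened the hypothesis to $f_x=0$ for all $x$. We determine what must be added to this hypothesis to reach the critical exponent.

A closed geodesic means a periodic orbit $\gamma\subset S^*M$, and $\ell(\gamma)$ is its least period. For $\omega\in\gamma$, let $\cP_\omega:(J(0),J'(0))\mapsto(J(\ell),J'(\ell))$ be the linearized Poincar\'e map on normal Jacobi fields. Let $V=\{J(0)=0\}$.

\begin{defn}
The closed geodesic $\gamma$ is \emph{stable} if $\sup_{m\in\Z}\|\cP_\omega^m\|<\infty$. It is \emph{focal} if, for some $\omega\in\gamma$ and $k\ge1$,
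\[
\cP_\omega^kV=V\qquad\text{and}\qquad\sup_{m\in\Z}\|\cP_\omega^{km}|_V\|<\infty .
\]
\end{defn}

Both properties are unchanged by reversing $\gamma$. Each forces all eigenvalues of $\cP_\omega$ to have modulus one.

\begin{theo}\label{t:o}
Let $\{u_j\}$ be a narrow sequence with defect measure $\mu$. Suppose that $f_x=0$ for all $x$, as holds for admissible sequences, and that $\mu(\gamma)=0$ whenever $\gamma$ is stable or focal. Then
\[
\|u_j\|_p=o(\lambda_j^{\delta(p)})\qquad\text{for all }2<p\le\infty .
\]
\end{theo}

\begin{theo}\label{t:geo}
\textup{(a)} Let $2<p<p_c$. Some narrow sequence on $M$ has maximal $L^p$ growth if and only if $M$ has a stable closed geodesic.

\textup{(b)} Some narrow sequence has maximal $L^{p_c}$ growth if and only if $M$ has a stable closed geodesic, a focal closed geodesic, or a narrow sequence with maximal $L^\infty$ growth.
\end{theo}

The last alternative in (b) requires a point with a positive measure set of recurrent directions \cite{STZ,Ga}.

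Both theorems come from a quantitative estimate. For $a\in L^2(S^d)$ let
\[
Ea(z)=(2\pi)^{-d/2}\int_{S^d}e^{iz\cdot\omega}a(\omega)\,d\omega,\qquad z\in\R^n.
\]
For $p_c\le p<\infty$, let $N_p(f)$ be the supremum of $\sum_k\|Ea_k\|_p^p$ over finite families with $\sum_k|a_k|^2\le f$ almost everywhere. Define
\[
Z_p(\mu)=\Big(\sum_{x\in M}N_p(f_x)\Big)^{1/p},\qquad
Z_\infty(\mu)=(2\pi)^{-d/2}\sup_{x\in M}\int_{S^*_xM}\sqrt{f_x}\,d\omega .
\]
These numbers are finite. Indeed, $N_p(f)\le C\|f\|_1^{p/2}$ by the Stein--Tomas theorem. Also $\sum_x\|f_x\|_1\le C$, because for small $\tau$ two distinct flow outs meet in at most two orbit segments. Finally, with $\sup\emptyset=0$, let
\[
m_{\rm s}(\mu)=\sup_{\gamma\text{ stable}}\frac{\mu(\gamma)}{\ell(\gamma)},\qquad
m_{\rm f}(\mu)=\sup_{\gamma\text{ focal}}\frac{\mu(\gamma)}{\ell(\gamma)} .
\]

\begin{theo}\label{t:main}
There are $C,\beta>0$, depending only on $(M,g)$ and $p$, such that every narrow sequence with defect measure $\mu$ satisfies
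\[
\limsup_{j\to\infty}\lambda_j^{-\delta(p)}\|u_j\|_p\le
\begin{cases}
Z_p(\mu),&p_c<p\le\infty,\\
Z_{p_c}(\mu)+C\big(m_{\rm s}(\mu)+m_{\rm f}(\mu)\big)^\beta,&p=p_c,\\
C\,m_{\rm s}(\mu)^\beta,&2<p<p_c .
\end{cases}
\]
\end{theo}

The next result shows that $Z_p(\mu)$ cannot be lowered and that no stable or focal geodesic can be omitted.

\begin{theo}\label{t:sharp}
\textup{(a)} Let $\mu$ be any invariant probability measure on $S^*S^n$, for the round metric, and let $p_c\le p\le\infty$. There are $L^2$-normalized spherical harmonics with defect measure $\mu$ and $\liminf\lambda_j^{-\delta(p)}\|u_j\|_p\ge Z_p(\mu)$.

\textup{(b)} Let $\gamma$ be a stable or focal closed geodesic on any $(M,g)$. There is a narrow sequence whose defect measure is supported on $\gamma$ and which has maximal $L^{p_c}$ growth. If $\gamma$ is stable, it can be taken to have maximal $L^p$ growth for all $2<p\le p_c$.
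\end{theo}

To treat $p_c$ we use tubes of all lengths. Fix a small $r_0<\frac1{100}\inj M$. For $\lambda^{-1}\le r\le r_0$, an \emph{$r$-tube} is the $\sqrt{r/\lambda}$-neighborhood of a geodesic segment of length $r$. Set
\[
\K_r(u)=\sup_{r\text{-tubes }\T}r^{-1/2}\|u\|_{L^2(\T)},\qquad \K(u)=\sup_{\lambda^{-1}\le r\le r_0}\K_r(u).
\]
A \emph{cluster} of frequency $\lambda$ is a function in the range of $1_{[\lambda-1,\lambda+1]}(P)$.

\begin{theo}\label{t:KN}
There are $C,\beta>0$ such that every cluster of frequency $\lambda\ge r_0^{-1}$ with $\|u\|_2=1$ satisfies
\[
C^{-1}\K(u)\le\lambda^{-1/p_c}\|u\|_{p_c}\le C\K(u)^\beta .
\]
\end{theo}

\begin{rem}
We do not claim optimal values of $\beta$, and Theorem~\ref{t:sharp}(b) produces quasimodes, not exact eigenfunctions. We treat only the Laplacian, whereas \cite{GT,Ga} also allow other operators.
\end{rem}

\subsection{Relation with previous results}

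The closest result is \cite[Theorem 2]{Ga}, which bounds $\limsup\lambda_j^{-d/2}\|u_j\|_\infty$ by $C_n\sup_x\int\sqrt{f_x}$ with an unspecified $C_n$. At a point through which all geodesics close, \cite[Theorem 3]{Ga} constructs quasimodes that reach $(2\pi)^{-d/2}\int\sqrt{f_x}$. The case $p=\infty$ of Theorem~\ref{t:main} closes this gap and contains the main theorem of \cite{GT}. For $p>p_c$, the qualitative statement already follows from \cite{Ga} by interpolation, and Canzani and Galkowski \cite{CG} obtain logarithmic gains under non-looping assumptions. In this range our contribution is the exact bound.

For $p<p_c$, maximal growth is equivalent to concentration in tubes of unit length \cite{So11,BS17}, and Sogge \cite{So11} showed that such concentration requires a closed geodesic. Toth and Zelditch \cite{TZ} and Sogge \cite[Section 4]{So11} suggested that the geodesic should also be stable. Theorem~\ref{t:geo}(a) confirms this. Blair \cite{Bl} recently proved quantitative gains in this range when the differential of the flow grows uniformly on an invariant set. The mechanism in our subcritical case is closely related to his.

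At $p_c$, an $o(1)$ gain for quantum ergodic sequences is due to Sogge \cite{So16}. Quantitative gains in nonpositive curvature are proved in \cite{So17,BS19,HS}. Zhang \cite{Zh} has recently obtained sharp logarithmic gains on products, on manifolds without conjugate points, and for Anosov flows. In those geometries these results give rates, which ours do not. Our theorems make no geometric assumption and come with a converse. To our knowledge the critical cases of Theorems~\ref{t:o}--\ref{t:main}, the role of focal geodesics, and Theorem~\ref{t:KN} are new.

Several ideas in the proofs are borrowed. Localizing a level set to a ball, and then passing from weak to strong type by \cite{BaSe}, is Sogge's adaptation \cite{So17} of an argument of Bourgain. We apply the theorem of \cite{BS17} inside the rescaled ball. The outcome is an analogue of the refined Stein--Tomas inequalities in $\R^n$; see \cite{FLS}. We also use a monodromy operator as in \cite{SjZw}, and we average over its powers much as \cite{SZ} averages over a first return map. The examples build on \cite{JZ,Ra,Ga}.

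\section{Local versions of Theorem~\ref{t:main}}

We write $h=\lambda^{-1}$, often omit the index $j$, and use the semiclassical calculus of \cite{Zw}. The value of $\beta>0$ may decrease from line to line.

\subsection{Known estimates}
Clusters with $\|u\|_2\le1$ satisfy \eqref{e:sogge} and
\begin{equation}\label{e:known}
\|\nabla u\|_\infty\le C\lambda^{1+d/2},\qquad
\|u\|_{L^2(B(x,r))}\le Cr^{1/2},\qquad
\|u\|_{L^{p_c,2}}\le C\lambda^{1/p_c}.
\end{equation}
The first bound follows from \eqref{e:sogge} and elliptic regularity. The second is in \cite{So16,So17}, and for $r<h$ it follows from \eqref{e:sogge}. The third is the Lorentz space bound of \cite{BaSe}.

Put $\|v\|_*=\|v\|_2+h^{-1}\|(h^2\Delta_g+1)v\|_2$. This norm controls $\|(1+|P-\lambda|)v\|_2$. Summing over unit spectral bands with Cauchy--Schwarz gives, for every $v$,
\begin{equation}\label{e:star}
\|v\|_{L^2(B(x,r))}\le Cr^{1/2}\|v\|_*,\qquad \|v\|_p\le C\lambda^{\delta(p)}\|v\|_*\quad(2\le p\le p_c).
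\end{equation}

Let $\rho\in\mathcal S(\R)$ be real, with $\hat\rho$ supported in $(-r_0,r_0)$, and let $K=\rho^2(P-\lambda)$. The Hadamard parametrix (see \cite[Chapters 2--3]{SoH}) gives the following standard facts, in which $D=\dist(x,y)$:
\begin{gather}
|K(x,y)|\le C\lambda^{d}(1+\lambda D)^{-d/2},\label{e:K1}\\
K(x,y)=(\lambda/D)^{d/2}\sum_\pm k_\pm(x,y)e^{\pm i\lambda D},\quad |k_\pm|+D|\nabla_yk_\pm|\le C\quad(h\le D\le10r_0).\label{e:K2}
\end{gather}
Moreover, if $x_j\to0$ in normal coordinates, then locally uniformly in $z,z'$,
\begin{equation}\label{e:K3}
h^dK(x_j+hz,x_j+hz')\to(2\pi)^{-n}\|\rho\|_2^2\int_{S^d}e^{i(z-z')\cdot\omega}\,d\omega .
\end{equation}

Finally we state the theorem of Blair and Sogge \cite[Theorem 1.1]{BS17}. On a closed manifold of dimension $N$, let $\|\psi\|_{KN}$ be the supremum of the $L^2$ norms of $\psi$ over $h^{1/2}$-neighborhoods of unit geodesic segments. Let $\frac{2(N+2)}N<q<\frac{2(N+1)}{N-1}$. If $\|\psi_h\|_2=1$ and $\|(h^2\Delta+1)^k\psi_h\|_2=O(h^k)$ for $k\le N$, then
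\begin{equation}\label{e:BS}
\|\psi_h\|_q\le Ch^{-\frac{N-1}2(\frac12-\frac1q)}\|\psi_h\|_{KN}^{\beta_0},\qquad \beta_0=\tfrac{2(N+1)}{q(N-1)}-1>0 .
\end{equation}

\subsection{Three local statements}
The first describes a narrow sequence at the scale of a wavelength.

\begin{theo}\label{t:point}
Let $\{u_j\}$ be narrow, with defect measure $\mu$. Let $x_j^1,\dots,x_j^N\to x$, with $\lambda_j\dist(x_j^k,x_j^l)\to\infty$ for $k\ne l$. Suppose that, in normal coordinates at $x$, $h^{d/2}u_j(x_j^k+hz)\to U^k(z)$ locally uniformly. Then $U^k=Ea_k$, where $\sum_k|a_k|^2\le f_x$ almost everywhere.
\end{theo}

The second matches each height with a tube length.

\begin{theo}\label{t:level}
Let $u$ be a cluster of frequency $\lambda\ge r_0^{-1}$ with $\|u\|_2=1$. For $0<\alpha\le\lambda^{d/2}$,
\[
\lambda^{-1}\alpha^{p_c}|\{|u|>\alpha\}|\le C\K_r(u)^\beta,\qquad r=\min(r_0,\lambda\alpha^{-4/d}).
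\]
\end{theo}

The third controls tubes much longer than a wavelength.

\begin{theo}\label{t:tube}
Let $\{u_j\}$ be narrow, with defect measure $\mu$. Let $r_j\le r_0$, $\lambda_jr_j\to\infty$ and $r_j\to r_\infty$. Then, with $C=C(M,g)$,
\[
\limsup_{j\to\infty}\K_{r_j}(u_j)^2\le\begin{cases}Cm_{\rm s}(\mu),&r_\infty>0,\\ Cm_{\rm f}(\mu),&r_\infty=0.\end{cases}
\]
\end{theo}

\begin{proof}[Proof that Theorem~\ref{t:level} implies Theorem~\ref{t:KN}]
The lower bound is H\"older's inequality, since an $r$-tube has $|\T|^{1/2-1/p_c}\approx r^{1/2}\lambda^{-1/p_c}$. For the upper bound, Theorem~\ref{t:level} and $\|u\|_\infty\le C\lambda^{d/2}$ give $\|u\|_{L^{p_c,\infty}}^{p_c}\le C\lambda\K(u)^\beta$. Now use \eqref{e:known} and
\begin{equation}\label{e:lorentz}
\|v\|_{p_c}^{p_c}\le C\|v\|_{L^{p_c,\infty}}^{p_c-2}\|v\|_{L^{p_c,2}}^2 .
\end{equation}
\end{proof}

\begin{proof}[Proof that Theorems~\ref{t:point}--\ref{t:tube} imply Theorem~\ref{t:main}]
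By \eqref{e:sogge} and \eqref{e:known}, the rescaled functions in Theorem~\ref{t:point} always have convergent subsequences. For $p=\infty$, apply that theorem at a maximum point of $|u_j|$, and note that $|Ea(0)|\le Z_\infty(\mu)$ if $|a|^2\le f_x$.

Let $p_c\le p<\infty$. Fix $0<\e<1$ and put $S_j=\{|u_j|>\e\lambda^{d/2}\}$. By the gradient bound, a ball of radius $c\e h$ centered in $S_j$ contributes at least $c_\e\lambda$ to $\|u_j\|_{p_c}^{p_c}\le C\lambda$. Hence $S_j$ is covered by $O_\e(1)$ balls of radius $h$. Any subsequence has a further subsequence along which the centers converge and their mutual distances, divided by $h$, converge in $[0,\infty]$. Merging centers at distance $O(h)$, we get $S_j\subset\bigcup_kB(x_j^k,Lh)$ with $L$ fixed and $\lambda\dist(x^k_j,x^l_j)\to\infty$ for $k\ne l$. Theorem~\ref{t:point}, applied at each limit point, gives
\begin{equation}\label{e:high}
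\limsup_j\lambda^{-p\delta(p)}\int_{S_j}|u_j|^p\le Z_p(\mu)^p .
\end{equation}
If $p>p_c$, the integral over $M\setminus S_j$ is at most $C(\e\lambda^{d/2})^{p-p_c}\lambda=C\e^{p-p_c}\lambda^{p\delta(p)}$, and we let $\e\to0$.

If $p=p_c$, apply \eqref{e:lorentz} to $u_j1_{M\setminus S_j}$. Only heights $\alpha\le\e\lambda^{d/2}$ occur, so by Theorem~\ref{t:level},
\[
\lambda^{-1}\int_{M\setminus S_j}|u_j|^{p_c}\le C\sup\{\K_r(u_j)^\beta:\ \e^{-4/d}h\le r\le r_0\}
\]
for large $j$. Theorem~\ref{t:tube}, applied along a diagonal subsequence, now gives
\begin{equation}\label{e:low}
\lim_{\e\to0}\limsup_j\lambda^{-1}\int_{M\setminus S_j}|u_j|^{p_c}\le C(m_{\rm s}(\mu)+m_{\rm f}(\mu))^\beta .
\end{equation}
Together with \eqref{e:high}, this is the critical case.

If $p<p_c$, apply \eqref{e:BS} on $M$. We have $\|u_j\|_{KN}\le C\K_{r_0}(u_j)$ by covering, so Theorem~\ref{t:tube} with $r_j=r_0$ proves the claim for one $q\in(2,p_c)$. Interpolation with $L^2$ and $L^{p_c}$ gives the rest.
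\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:o} and~\ref{t:geo}]
Theorem~\ref{t:o} is the case of Theorem~\ref{t:main} in which the right sides vanish. The ``if'' parts of Theorem~\ref{t:geo} follow from Theorem~\ref{t:sharp}(b) and from the fact, seen above, that $S_j\ne\emptyset$ implies $\|u_j\|_{p_c}^{p_c}\ge c_\e\lambda$. For the ``only if'' parts, pass to a subsequence that has maximal growth and a defect measure. Then (a) follows from Theorem~\ref{t:main}. Part (b) follows from \eqref{e:low}, because $S_j$ is eventually empty when $\|u_j\|_\infty=o(\lambda^{d/2})$.
\end{proof}

\section{Proof of Theorem~\ref{t:point}}

Let $\Omega\subset S^d$ be open. Choose $\Phi_k$ with $\hat\Phi_k\in C_c^\infty(\R^n)$ such that $\Omega_0=S^d\cap\bigcup_k\supp\hat\Phi_k$ lies in $\Omega$. Let $\chi$ be a cutoff in the chart, equal to $1$ near $x$, and put
\begin{equation}\label{e:test}
\phi_j(y)=h^{-\frac{n+1}2}\chi(y)\sum_k\Phi_k\Big(\frac{y-x_j^k}h\Big).
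\end{equation}
By dominated convergence, $\langle u_j,\phi_j\rangle\to\sum_k\int U^k\bar\Phi_k$.

Take $\rho$ as in Section 2 with $\rho(0)=1$, and let $e_j=\rho(P-\lambda)\phi_j$. The cluster $(1-\rho(P-\lambda))u_j$ is $o(1)$ in $L^2$, hence $o(h^{-d/2})$ in $L^\infty$. Since $\|\phi_j\|_1=O(h^{d/2})$, we get $\langle u_j,\phi_j\rangle=\langle u_j,e_j\rangle+o(1)$.

In $\|e_j\|_2^2=\langle K\phi_j,\phi_j\rangle$, the terms with distinct centers tend to zero by \eqref{e:K1}. So by \eqref{e:K3},
\[
\|e_j\|_2^2\to(2\pi)^{-n}\|\rho\|_2^2\sum_k\|\hat\Phi_k\|^2_{L^2(S^d)} .
\]
The sequence $\phi_j$ is microlocalized in $\{x\}\times\bigcup_k\supp\hat\Phi_k$, and $\rho(P-\lambda)$ localizes to $S^*M$. By Egorov's theorem, $e_j$ is microlocalized in the compact set $\Lambda=\bigcup_{|t|\le r_0}G_t\Omega_0$. If $A=\operatorname{Op}_h(a)$ with $a=1$ near $\Lambda$, then $|\langle u_j,e_j\rangle|\le\|A^*u_j\|_2\|e_j\|_2+o(1)$. Letting $a\downarrow1_\Lambda$ gives
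\[
\Big|\sum_k\int U^k\bar\Phi_k\Big|^2\le2r_0\,\nu_x(\Omega)\,(2\pi)^{-n}\|\rho\|_2^2\sum_k\|\hat\Phi_k\|^2_{L^2(S^d)} .
\]
Now let $\hat\rho\to\frac\pi{r_0}1_{[-r_0,r_0]}$ in $L^2$, keeping $\rho(0)=1$. Then $\|\rho\|_2^2\to\pi/r_0$, and
\begin{equation}\label{e:dual}
\Big|\sum_k\int U^k\bar\Phi_k\Big|^2\le(2\pi)^{-d}\,\nu_x(\Omega)\sum_k\|\hat\Phi_k\|^2_{L^2(S^d)} .
\end{equation}
Note that $\int Ea\,\bar\Phi=(2\pi)^{-d/2}\int_{S^d}a\,\overline{\hat\Phi}\,d\omega$. With $\Omega=S^d$, the Riesz representation theorem therefore gives $U^k=Ea_k$ with $a_k\in L^2(S^d)$. For general $\Omega$, \eqref{e:dual} says that $\sum_k\int_\Omega|a_k|^2\le\nu_x(\Omega)$. By outer regularity, $\sum_k|a_k|^2d\omega\le\nu_x$. Taking absolutely continuous parts completes the proof.\qed

\section{Proof of Theorem~\ref{t:level}}

\subsection{Uniformity in the metric}
We need \eqref{e:BS} for a compact family of metrics. We deduce this from the statement for one manifold by adding two variables. Let $X=\R^n/(20\Z)^n$, and let $q,\beta_0$ be as in \eqref{e:BS} with $N=n+2$. Note that $2<q<p_c$.

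\begin{lem}\label{l:uniform}
Let $\mathcal G$ be a $C^\infty$-compact set of metrics on $X$. Suppose $g\in\mathcal G$, $R\ge1$, and $R^{-k}\|(\Delta_g+R^2)^kw\|_2\le1$ for $0\le k\le n+2$. Then
\[
\|w\|_q\le C_{\mathcal G}R^{\delta(q)}\big(\|w\|_{KN}+R^{-1/2}\big)^{\beta_0},
\]
where $\|\cdot\|_{KN}$ is defined using $g$ and $h=R^{-1}$.
\end{lem}

\begin{proof}
Suppose the estimate fails with constant $j$ for $(g_j,R_j,w_j)$. Sobolev embedding shows that $R_j\to\infty$. Passing to a subsequence, we may assume $\|g_j-g_\infty\|_{C^j}\le2^{-j^2}$ and $R_j\ge4^{j+6}$.

Let $Y=\R^2/(20\Z)^2$, with variable $\sigma$, and let $c_j=(2^{-j},0)$. Fix $\chi\in C_c^\infty(B(0,1);[0,1])$ equal to $1$ on $B(0,\frac12)$. Then
\[
\tilde g=|d\sigma|^2+g_\infty+\sum_j\chi\big(2^{j+2}(\sigma-c_j)\big)(g_j-g_\infty)
\]
is a smooth metric on $X\times Y$. The summands have disjoint supports, and $\tilde g=|d\sigma|^2+g_j$ where $|\sigma-c_j|\le2^{-j-3}$. Put
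\[
W_j=w_j(x)R_j^{1/2}\chi\big(R_j^{1/2}(\sigma-c_j)\big),\qquad W_j'=e^{iR_j\sigma_1}\chi(\sigma-(5,0)).
\]
These functions are supported in disjoint regions, on each of which $\tilde g$ is a product. Hence $\|W_j+W_j'\|_2\approx1$, and after normalization $W_j+W_j'$ satisfies the hypotheses of \eqref{e:BS} with $h=R_j^{-1}$. Since $W'_j$ is bounded, $\|W_j'\|_{KN}\le CR_j^{-1/2}$.

We claim that $\|W_j\|_{KN}\le C\|w_j\|_{KN}$. Since $\partial_\sigma\tilde g=0$ at $\sigma=c_j$, a unit speed geodesic $(x(t),\sigma(t))$ satisfies $|\ddot\sigma|\le C|\sigma-c_j|$. So there is $c>0$, independent of $j$, with the following property. If $|\sigma-c_j|\le2R_j^{-1/2}$ at both ends of an interval of length at most $c$, then $|\sigma-c_j|\le4R_j^{-1/2}$ throughout it. On such an interval $x(t)$ is a $g_j$-geodesic of speed at most one. Thus the part of any tube that lies in $\supp W_j$ projects into boundedly many $g_j$-tubes. The claim follows on integrating in $\sigma$.

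Now \eqref{e:BS} on $(X\times Y,\tilde g)$ gives
\[
R_j^{\frac12-\frac1q}\|w_j\|_q\le CR_j^{\frac{n+1}2(\frac12-\frac1q)}\big(\|w_j\|_{KN}+R_j^{-1/2}\big)^{\beta_0},
\]
which contradicts the choice of $w_j$.
\end{proof}

\subsection{Localization to one ball}
Let $S=\{|u|>\alpha\}$, and for $Q\subset M$ write $m(Q)=\lambda^{-1}\alpha^{p_c}|S\cap Q|$. We must bound $m(M)$.

Suppose first that $\lambda\alpha^{-4/d}\ge r_0$, so that $\alpha\le C\lambda^{d/4}$. Let $q_0$ be an exponent allowed in \eqref{e:BS} for $N=n$. Since $\frac d4(p_c-2)=1$, Chebyshev's inequality gives
\[
m(M)\le\lambda^{-1}\alpha^{p_c-q_0}\|u\|_{q_0}^{q_0}\le C\K_{r_0}(u)^\beta .
\]

In the remaining case, $\alpha^2=(\lambda/r)^{d/2}$ with $h\le r\le r_0$. Partition $M$ into cells $Q\subset B(x_Q,r)$, where the $x_Q$ form a maximal $r$-separated set. Choose $\rho\ge1$ on $[-1,1]$, so that
\begin{equation}\label{e:TT}
|\langle u,F\rangle|^2\le\langle KF,F\rangle\qquad\text{for all }F\in L^2(M).
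\end{equation}
Take $F=1_Su/|u|$ and expand the right side over pairs of cells. By \eqref{e:K1}, pairs at distance more than $Ar$ contribute at most $CA^{-d/2}\alpha^2|S|^2$. For a large fixed $A$, this is absorbed by the left side, which is at least $\alpha^2|S|^2$. Each cell is within $Ar$ of boundedly many others, so the dual of \eqref{e:star} gives
\[
\alpha^2|S|^2\le C\sum_Q\|\rho(P-\lambda)1_QF\|_2^2\le C\lambda^{2/p_c}|S|\max_Q|S\cap Q|^{1-2/p_c}.
\]
Equivalently,
\begin{equation}\label{e:cell}
m(M)\le C\max_Qm(Q)^{1-2/p_c}.
\end{equation}

\subsection{Rescaling the ball}
Fix $Q$ and put $R=\lambda r$. For a function $v$ on $M$, write $\tilde v(z)=r^{d/2}v(\exp_{x_Q}rz)$. Let $g'$ be the pullback of $r^{-2}g$ on $|z|\le5$, joined by a fixed cutoff to the flat metric on the part of $X$ where $|z|\ge6$. As $x_Q$ and $r$ vary, these metrics stay in a compact set. Let $w=\chi\tilde u$, where $\chi\in C_c^\infty(B(0,2);[0,1])$ equals $1$ on $B(0,1)$. Then $\|w\|_{KN}\le\K_r(u)$.

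We check the hypothesis of Lemma~\ref{l:uniform}. If $v$ is a cluster with $\|v\|_2\le C$, then \eqref{e:known} shows that each $(R^{-2}\Delta_{g'})^k\tilde v$ is bounded in $L^2(B(0,3))$. By interior elliptic estimates, each $R^{-k}\nabla^k\tilde v$ is bounded in $L^2(B(0,2))$. With $\mathcal L=R^{-1}(\Delta_{g'}+R^2)$ we have
\[
\mathcal L^kw=\sum_{i=0}^k\binom ki(\operatorname{ad}_{\mathcal L}^i\chi)\,\mathcal L^{k-i}\tilde u .
\]
Here $\operatorname{ad}_{\mathcal L}^i\chi$ is $R^{-i}$ times a differential operator of order at most $i$. Also $\mathcal L^{k-i}\tilde u=\tilde v$ for the bounded cluster $v=(r\lambda^{-1}(\Delta_g+\lambda^2))^{k-i}u$. Hence $\|\mathcal L^kw\|_2\le C_k$.

Now $|w|>R^{d/4}$ on a set of measure $r^{-n}|S\cap Q|=m(Q)R^{-d/2}$. Chebyshev's inequality and the lemma give
\[
m(Q)\le R^{-q\delta(q)}\|w\|_q^q\le C\big(\K_r(u)+R^{-1/2}\big)^{q\beta_0}.
\]
Covering $B(0,2)$ by $O(R^{d/2})$ tubes, we also have $m(Q)\le\|w\|_2^2\le CR^{d/2}\K_r(u)^2$. Use the first bound if $R\ge\K_r(u)^{-2/d}$ and the second otherwise. Since $\K_r(u)\le C$, we obtain $m(Q)\le C\K_r(u)^\beta$, and \eqref{e:cell} completes the proof.\qed

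\section{Proof of Theorem~\ref{t:tube}}

Write $r=r_j$ and $s=\sqrt{hr}$, so that $h/s=s/r\to0$. We may assume that the upper limit in the theorem is some $\theta>0$. Pass to a subsequence with $r$-tubes $\T_j$ such that $r^{-1}\|u_j\|^2_{L^2(\T_j)}\to\theta$ and the initial covectors of the core segments converge to some $\omega_0$. Let $\gamma^\pm$ be the orbits of $\pm\omega_0$. Set $m^\pm=\mu(\gamma^\pm)/\ell(\gamma^\pm)$ if these orbits are closed, and $m^\pm=0$ otherwise.

We shall show that
\begin{equation}\label{e:mass}
\theta\le C(m^++m^-),
\end{equation}
so that $\gamma^\pm$ are closed. We then show that they are stable if $r_\infty>0$ and focal if $r_\infty=0$. These two facts prove the theorem.

\subsection{Microlocalization to the limiting geodesic}
A parallel normal frame along $\gamma^+$ defines Fermi coordinates $(t,y)\in\R\times B(0,y_0)$, which map to $M$ by a local diffeomorphism. Pull back $g$, $u$ and $\mu$, and let $(\tau,\eta)$ be the dual variables. Then
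\begin{equation}\label{e:fermi}
g^{tt}=1+\mathcal R(t)y\cdot y+O(|y|^3),\qquad g^{ta}=O(|y|^2),\qquad g^{ab}=\delta_{ab}+O(|y|^2),
\end{equation}
where $J''+\mathcal RJ=0$ is the Jacobi equation. The orbits $\gamma^\pm$ lift to $\Gamma^\pm=\{y=\eta=0,\ \tau=\pm1\}$. Invariance and finiteness of $\mu$ give $\mu|_{\Gamma^\pm}=m^\pm dt$. The core geodesic of $\T_j$ is a graph $y=y_j(t)$, with $y_j\to0$ in $C^\infty([-r_0,2r_0])$. For large $j$,
\[
\T_j\subset\T(2),\qquad\text{where }\ \T(c)=\{-r\le t\le2r,\ |y-y_j(t)|\le cs\}.
\]

Let $\chi\in C_c^\infty((-2,2);[0,1])$ equal $1$ on $[-1,1]$, and put $\chi_0(y)=\chi(4|y|/y_0)$. For small $\e>0$ define, by Weyl quantization on $\R^n$,
\[
a_\e^\pm=\chi\big(|(y,\tau\mp1,\eta)|/\e\big),\qquad v_\e^\pm=(a_\e^\pm)^w\chi_0u .
\]
We claim that
\begin{equation}\label{e:transv}
\|u-v_\e^+-v_\e^-\|_{L^2(\T(4))}^2=O_\e(s)=o(r).
\end{equation}
Let $\mathsf p=|\xi|_g^2-1$. Over a small neighborhood of $[-r_0,2r_0]\times\{0\}$ we can write $1-(a_\e^+)^w-(a_\e^-)^w=B_0+\sum_{i=1}^dB_i$. Here $B_0$ is microsupported away from $\{\mathsf p=0\}$, and $B_i$ is compactly microsupported in $\{\partial_{\eta_i}\mathsf p\ne0\}$. Ellipticity gives $\|B_0u\|_2=O(h)$. On the microsupport of $B_i$, the flow is uniformly transverse to the level sets of the $i$th component of $y-y_j(t)$. The energy estimate for the factored first order equation (\cite{KTZ}, \cite[Section 7.4]{Zw}) bounds the $L^2$ norm of $B_iu$ on each of these hypersurfaces by $C_\e\|u\|_*$. Integrating over a range of levels of length $8s$ proves \eqref{e:transv}.

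The field $H_{\mathsf p}$ is tangent to $\Gamma^\pm$, so $H_{\mathsf p}a_\e^\pm$ is bounded uniformly in $\e$. Let $\chi_1(t)=\chi(t/2r_0)$ and $a=\chi_1(a_\e^++a_\e^-)$. Regard $\chi_1\chi_0(v_\e^++v_\e^-)$ as a function on $M$. Since $(h^2\Delta_g+1)u=o_{L^2}(h)$, the bounds \eqref{e:transv} and \eqref{e:star} give
\[
\theta\le C\limsup_j\|\chi_1\chi_0(v_\e^++v_\e^-)\|_*^2\le C\int\big(a^2+|H_{\mathsf p}a|^2\big)\,d\mu .
\]
Letting $\e\to0$ proves \eqref{e:mass}, by dominated convergence.

\subsection{Extraction of a wave packet}
We call $\phi_j\in L^2(\R^d)$ a \emph{packet} if, for some $(\bar y_j,\bar\eta_j)\to0$,
\begin{equation}\label{e:packet}
\|\phi_j\|\le C,\qquad\|(y-\bar y_j)\phi_j\|\le Cs,\qquad\|(hD_y-\bar\eta_j)\phi_j\|\le Ch/s .
\end{equation}
From now on constants may depend on $\theta$. Let $\chi_j(t,y)=\chi(|y-y_j(t)|/2s)$ and $F=1_{[-r,2r]}(t)\chi_ju$. Then $\|F\|_2^2\le Cr$ and $\langle u,F\rangle\ge\theta r/2$. So \eqref{e:TT} gives $\langle KF,F\rangle\ge\theta^2r^2/4$.

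Divide $[-r,2r]$ into $N$ equal intervals $I_k$, and split $F=\sum F_k$ accordingly. For large $j$, each $F_k$ is supported in a ball of radius $Cr/N$. The dual of \eqref{e:star} gives $|\langle KF_k,F_l\rangle|\le C(r/N)\|F_k\|_2\|F_l\|_2$, so the terms with $|k-l|\le1$ total at most $Cr^2/N$. Fix $N$ large. Then $|\langle KF_k,F_l\rangle|\ge cr^2$ for some $k,l$ with $|k-l|\ge2$. Since $\|F_l\|_1\le Crs^{d/2}$, there is $x_j\in\supp F_l$ with $|KF_k(x_j)|\ge crs^{-d/2}$.

On $\T(4)\cap\{t\in I_k\}$, the distance $D=\dist(x_j,\cdot)$ is comparable to $r$, so $\lambda/D\approx s^{-2}$. By \eqref{e:K2}, for one choice of sign,
\begin{equation}\label{e:corr}
\Big|\int_{I_k}\langle u(t,\cdot),\phi_{j,t}\rangle_{L^2(\R^d)}\,dt\Big|\ge cr,\qquad
\overline{\phi_{j,t}}=s^{d/2}(\lambda/D)^{d/2}k_\pm e^{\pm i\lambda D}\chi_j\sqrt{\det g}.
\end{equation}
These functions satisfy \eqref{e:packet} uniformly in $t\in I_k$, with $\bar y_j=y_j(t)$ and $\bar\eta_j=\mp\partial_yD(t,y_j(t))$. Indeed, the amplitude is $O(s^{-d/2})$, its $y$-derivatives are $O(s^{-1-d/2})$, and $\partial_yD$ varies by $O(s/r)=O(h/s)$ on the support. Also $\bar\eta_j\to0$. This is because $x_j$ is within $o(r)$ of the core geodesic, so that $\nabla D$ is asymptotically tangent to it.

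\subsection{The monodromy operator}
Let $\ell=\ell(\gamma^+)$. The holonomy gives an orthogonal matrix $O$ with $u(t+\ell,Oy)=u(t,y)$. The functions $v_\e^\pm$ have the same symmetry, since all cutoffs are radial. We treat $v_\e^+$; reversing $t$ gives the same conclusions for $v_\e^-$.

By \eqref{e:fermi}, $-h^2\Delta_g-1$ has Weyl symbol $\mathsf p+h\mathsf p_1+O(h^2)$ with $\mathsf p_1|_{y=0}=0$. Near $\Gamma^+$ we have $\mathsf p=e\cdot(\tau-b)$, where $e=2$ on $\Gamma^+$ and
\[
b(t,y,\eta)=1-\tfrac12\big(|\eta|^2+\mathcal R(t)y\cdot y\big)+O(|(y,\eta)|^3).
\]
Extend $b$ as a real symbol, with $b-1$ compactly supported in $(y,\eta)$. For $a=a_\e^+$, the composition formula gives
\begin{gather*}
(hD_t-b^w)a^w=(a/e)^w(-h^2\Delta_g-1)+hc_\e^w+O_\e(h^2),\\
c_\e=\tfrac1{2i}\big(\{\tau-b,a\}+\{\mathsf p,a/e\}\big)-a\mathsf p_1/e .
\end{gather*}
Both Hamilton fields are tangent to $\Gamma^+$. Hence $c_\e$ is bounded uniformly in $\e$ and vanishes on $\Gamma^+$, and its support shrinks to $\Gamma^+$. With $I=[-r_0,2r_0+\ell]$, dominated convergence for $\mu$ gives
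\[
\lim_{\e\to0}\limsup_jh^{-1}\|(hD_t-b^w)v_\e^+\|_{L^2(I\times\R^d)}=0 .
\]
Now let $\e$ tend to zero with $j$, so slowly that the left side of \eqref{e:transv} is still $o(r)$, the functions $v^\pm=v_\e^\pm$ are bounded in $L^2(I\times\R^d)$, and they solve their first order equations up to $o(h)$. By \eqref{e:transv}, we may replace $u$ in \eqref{e:corr} by $v^++v^-$. After passing to a subsequence, and reversing $t$ if necessary, we find $t_j\to t_\infty$ and a packet $\phi_j$ with
\begin{equation}\label{e:corr2}
|\langle v^+(t_j),\phi_j\rangle|\ge c>0 .
\end{equation}

Let $U(t,t')$ be the unitary propagator of $hD_t-b^w$, and put $\cM_j\psi=(U(t_j+\ell,t_j)\psi)\circ O$. Duhamel's formula gives
\begin{equation}\label{e:fixed}
\|v^+(t_j)\|\le C,\qquad \|\cM_jv^+(t_j)-v^+(t_j)\|\to0 .
\end{equation}
Fix $k\ge1$. By Egorov's theorem \cite[Theorem 11.1]{Zw}, uniformly for $a$ in bounded subsets of $C_c^\infty(\R^{2d})$,
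\begin{equation}\label{e:egorov}
\cM_j^ka^w\cM_j^{-k}=(a\circ\kappa_j)^w+O_k(h).
\end{equation}
The symplectic maps $\kappa_j$ fix $0$ and converge in $C^\infty$ to a map $\kappa$. The linearized flow of $\tau-b$ is the Jacobi equation. So, if $\omega$ is the point of $\gamma^+$ at $t_\infty$,
\[
d\kappa(0)=\cP_\omega^{-k}=:\begin{pmatrix}A_k&B_k\\C_k&D_k\end{pmatrix}.
\]

\subsection{Decay of overlaps}
Write $|\cdot|$ for the largest modulus of an entry of a matrix. With the convention $0/0=0$, put
\[
L_k=\max\big(|A_k|,\ |D_k|,\ |B_k|/r_\infty,\ r_\infty|C_k|\big)\in(0,\infty].
\]

\begin{lem}\label{l:overlap}
We have $\limsup_j|\langle\cM_j^k\phi_j,\phi_j\rangle|\le CL_k^{-1/5}$, with $C$ independent of $k$.
\end{lem}

\begin{proof}
Write $z=(y,\eta)$, $\bar z=(\bar y_j,\bar\eta_j)$, $\phi=\phi_j$ and $\psi=\cM_j^k\phi_j$. Set $s_i=s$ for the position coordinates and $s_i=h/s$ for the momentum coordinates. Then $s_i\to0$ and $h=o(s_i)$. By Taylor's formula and \eqref{e:packet}, $\|(a^w-a(0))\phi\|\to0$ uniformly for $a$ in bounded subsets of $C_c^\infty$. By \eqref{e:egorov}, the same holds for $\psi$.

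Choose indices $i,l$ such that the entry $c=\partial_l\kappa^i(0)$ satisfies $|c|s_l/s_i\to L_k$. Let $X$ be the Weyl quantization of the real symbol $\big(\chi(|z|)(z_i-\bar z_i)\big)\circ\kappa_j$. By \eqref{e:packet} and \eqref{e:egorov},
\[
\|X\psi\|\le Cs_i+O_k(h)\le C's_i
\]
for large $j$, with $C'$ independent of $k$.

Let $z_{l'}$ be the variable conjugate to $z_l$, so that $s_ls_{l'}=h$. Put $T_\sigma=\exp\big(\pm\sqrt{-1}\,\sigma(z_{l'}^w-\bar z_{l'})/s_{l'}\big)$, with the sign chosen so that conjugation by $T_\sigma$ translates $z_l$ by $\sigma s_l$. Then $\|T_\sigma\phi-\phi\|\le C|\sigma|$. Weyl quantization is exactly covariant under translations, so
\[
T_{-\sigma}XT_\sigma=X+\sigma s_lm_j^w .
\]
For fixed $\sigma\neq0$, the difference quotients $m_j$ are bounded in $C_c^\infty$ and $m_j(0)\to c$. Thus $m_j^w\psi=c\psi+o(1)$, and
\[
\sigma s_l\big(c\langle T_\sigma\psi,\psi\rangle+o(1)\big)=\langle T_\sigma\psi,X\psi\rangle-\langle X\psi,T_{-\sigma}\psi\rangle=O(s_i).
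\]
It follows that
\[
\limsup_j|\langle T_\sigma\psi,\psi\rangle|\le C\min\big(1,(L_k|\sigma|)^{-1}\big)\le C(L_k|\sigma|)^{-1/2}.
\]
The average $\psi_\e=\e^{-1}\int_0^\e T_\sigma\psi\,d\sigma$ therefore satisfies $\limsup_j\|\psi_\e\|\le C(L_k\e)^{-1/4}$. On the other hand $|\langle\psi-\psi_\e,\phi\rangle|\le C\e$. Take $\e=L_k^{-1/5}$, or let $\e\to0$ if $L_k=\infty$.
\end{proof}

We can now finish the proof. By the Jordan normal form, if the positive powers of a matrix are unbounded, their norms tend to infinity.

Suppose that $r_\infty>0$ and $\gamma^+$ is not stable. Since $\cP_\omega$ is symplectic, $\|\cP_\omega^{-k}\|=\|\cP_\omega^k\|\to\infty$. Hence $L_k\to\infty$.

Suppose instead that $r_\infty=0$ and $\gamma^+$ is not focal. Then $L_k=\infty$ unless $B_k=0$, that is, unless $\cP_\omega^kV=V$. Such $k$, if there are any, are the multiples of some $k_0$. For these, $D_{mk_0}=D_{k_0}^m$ and $A_{mk_0}=(D_{k_0}^{-m})^{T}$. As $\gamma^+$ is not focal, one of these two sequences is unbounded, and again $L_k\to\infty$.

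In either case, \eqref{e:fixed}, the unitarity of $\cM_j$ and Lemma~\ref{l:overlap} give, for every $N$,
\[
\limsup_j|\langle v^+(t_j),\phi_j\rangle|^2\le C\limsup_j\Big\|\frac1N\sum_{k=1}^N\cM_j^k\phi_j\Big\|^2\le\frac CN\Big(1+\sum_{k=1}^NL_k^{-1/5}\Big).
\]
The right side tends to zero as $N\to\infty$, which contradicts \eqref{e:corr2}.\qed

\section{The examples: proof of Theorem~\ref{t:sharp}}

\subsection{Spherical harmonics}
We take $p<\infty$; for $p=\infty$, use the same construction with one point $x$ and $a=\sqrt{f_x}$. On $S^n$ the map $G_\pi$ is induced by the antipodal isometry, so $N_p(f_{-x})=N_p(f_x)$. Choose finitely many distinct points $x_i$, no two antipodal, and finite families with $\sum_k|a_{ik}|^2\le f_{x_i}$, so that $2\sum_{i,k}\|Ea_{ik}\|_p^p$ is as close as we wish to $Z_p(\mu)^p$.

Let $\mu_i$ be the image of $dt\otimes\sum_k|a_{ik}|^2d\omega$ on $[0,2\pi)\times S^*_{x_i}S^n$ under $(t,\omega)\mapsto G_t\omega$. The $\mu_i$ are mutually singular and each is at most $\mu$. So $\mu-\sum\mu_i$ is a nonnegative invariant measure. Approximate it weakly by a finite combination $\mu''$ of invariant measures on oriented great circles. Approximate each $a_{ik}$ in $L^2$ by a smooth $a_{ik}'$, and define $\mu_i'$ accordingly. By the Stein--Tomas theorem, $Ea'_{ik}$ approximates $Ea_{ik}$ in $L^p$.

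Let $\Pi_j$ be the projection onto harmonics of degree $j$. The classical asymptotics of Gegenbauer polynomials show that $h^d\Pi_j(x,y)$ is bounded, tends to zero when $\dist(x,\pm y)/h\to\infty$ for both signs, and satisfies \eqref{e:K3} with $\|\rho\|_2$ replaced by $1$. Choose $x_j^{ik}\to x_i$ with mutual distances $\gg h$. Define $\phi_j$ as the sum over $i$ of the functions \eqref{e:test}, with $\hat\Phi_{ik}|_{S^d}=a_{ik}'$. Then $\psi_j=(2\pi)^{(n+1)/2}\Pi_j\phi_j$ satisfies
\[
h^{d/2}\psi_j(x_j^{ik}+hz)\to Ea_{ik}'(z),\qquad\|\psi_j\|_2^2\to2\pi\sum_{i,k}\|a_{ik}'\|_2^2 .
\]
By Theorem~\ref{t:point} and invariance, every defect measure of $\psi_j$ dominates $\sum\mu_i'$. The total masses agree, so the defect measure is $\sum\mu_i'$.

As in \cite{JZ}, a finite combination $\psi_j''$ of rotated highest weight harmonics of degree $j$ has defect measure $\mu''$. It satisfies $\|\psi_j''\|_\infty=O(h^{-d/4})$. Since $\mu''\perp\sum\mu_i'$, the harmonic $\psi_j+\psi_j''$ has defect measure $\sum\mu_i'+\mu''$. It has the same rescaled limits as $\psi_j$, and its modulus is even. Hence
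\[
\liminf_j\lambda^{-p\delta(p)}\|\psi_j+\psi_j''\|_p^p\ge2\sum_{i,k}\|Ea_{ik}'\|_p^p .
\]
A diagonal argument over the approximations, followed by normalization, proves (a).

\subsection{Beams on stable and focal geodesics}
Use the coordinates \eqref{e:fermi}. In the focal case, put $t=0$ at the point $\omega$ in the definition. Let $S(t)$ be the propagator of $D_t+\mathsf H(t)$, where $\mathsf H(t)=\frac12(-\Delta_z+\mathcal R(t)z\cdot z)$. Then $\hat\cP\psi=(S(\ell)\psi)\circ O$ is a metaplectic operator over $\cP_\omega$. We claim that for each small $\e>0$ there are $\psi\in\mathcal S(\R^d)$ and $|\zeta|=1$ with
\begin{equation}\label{e:approx}
\|\psi\|\le C,\qquad\|\hat\cP\psi-\zeta\psi\|\le C\e,\qquad\|S(t)\psi\|_{L^{p_c}([0,\ell/2]\times\R^d)}\ge c .
\end{equation}

If $\gamma$ is stable, then $\cP_\omega$ lies in a compact subgroup of the symplectic group, so it is conjugate to a unitary matrix. Hence $\hat\cP$ has a Gaussian eigenvector, which we take as $\psi$ for all $\e$.

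If $\gamma$ is focal, then $\hat\cP^k\psi(z)=\zeta_0e^{iQ(z)}\psi(A^{-1}z)$. Here $|\zeta_0|=1$, $Q$ is a real quadratic form, and $\{A^m\}_{m\in\Z}$ is bounded. So $A$ preserves a positive definite form $Q_0$. The function $\phi_\e=\e^{-d/2}e^{-Q_0(z)/\e^2}$ satisfies $\|\hat\cP^k\phi_\e-\zeta_0\phi_\e\|=O(\e^2)$. For each of the $k$ roots of $\zeta^k=\zeta_0$, put
\[
\psi_\zeta=\frac1k\sum_{m=0}^{k-1}\zeta^{-m}\hat\cP^m\phi_\e .
\]
Each $\psi_\zeta$ satisfies the first two bounds in \eqref{e:approx}, and $\sum_\zeta\psi_\zeta=\phi_\e$. By Duhamel's formula, $\|S(t)\phi_\e-\phi_\e\|\le Ct\e^{-2}$. So for $0\le t\le c\e^2$, the function $S(t)\phi_\e$ keeps a fixed amount of mass in $|z|\le\e$. H\"older's inequality gives $\|S(t)\phi_\e\|_{L^{p_c}(\R^d)}^{p_c}\ge c\e^{-2}$ for these $t$. Thus $\phi_\e$, and hence some $\psi_\zeta$, satisfies the third bound. This proves the claim.

Let $\vartheta$ be smooth, equal to $0$ on $[0,\ell/2]$ and to $1$ near $\ell$. For $0\le t\le\ell$ set
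\[
W(t)=S(t)\big(\psi-\vartheta(t)\hat\cP^{-1}(\hat\cP\psi-\zeta\psi)\big).
\]
This extends smoothly by $W(t+\ell,Oz)=\zeta W(t,z)$, and $\|(D_t+\mathsf H)W(t)\|\le C\e$. When $e^{i\ell/h}\zeta=1$, the function
\[
v=h^{-d/4}e^{it/h}\chi_0(y)W(t,h^{-1/2}y)
\]
is invariant under $(t,y)\mapsto(t+\ell,Oy)$. It defines a function on $M$, on summing over the finitely many branches if the geodesic crosses itself. By \eqref{e:fermi},
\[
\|(h^2\Delta_g+1)v\|_2\le C\e h+O_\e(h^{3/2}).
\]
Self-crossings are transverse. So for fixed $\e$ and $2\le p\le p_c$, we have $h^{\delta(p)}\|v\|_p\to\|W\|_{L^p([0,\ell]\times\R^d)}$ as $h\to0$, and $v$ concentrates microlocally on $\gamma$.

Let $\e\to0$, with $h\to0$ sufficiently fast. We obtain an $L^2$-bounded sequence $v_j$ concentrating on $\gamma$, with $(h^2\Delta_g+1)v_j=o_{L^2}(h)$ and $\|v_j\|_{p_c}\ge c\lambda^{1/p_c}$. In the stable case $\psi$ is fixed, so $\|v_j\|_p\ge c_p\lambda^{\delta(p)}$ for all $2\le p\le p_c$. Choose $\e_j\to0$ with $\|(P-\lambda)v_j\|_2\le\e_j^2$, and let $u_j=1_{[\lambda-\e_j,\lambda+\e_j]}(P)v_j$. Then $\|u_j-v_j\|_*\to0$, so by \eqref{e:star} the lower bounds persist. In particular $\|u_j\|_2\approx1$, by \eqref{e:sogge}. Normalizing $u_j$ proves (b).\qed

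\begin{rem}
Maximal growth can occur at $p_c$ and at no other exponent. Take a sphere of revolution made of two smooth caps joined by a flat cylinder of length $L$, and let $\gamma$ be a meridian. Rotation gives a periodic Jacobi field that vanishes at the poles, so $\gamma$ is focal. This field is constant along the cylinder and changes sign across a cap. The transfer matrices of the Jacobi equation are therefore $\left(\begin{smallmatrix}1&L\\0&1\end{smallmatrix}\right)$ on the cylinder and $-\left(\begin{smallmatrix}1&c_i\\0&1\end{smallmatrix}\right)$ on the caps. So $\cP_\omega$ is a shear by $2L+c_1+c_2$, and $\gamma$ is not stable when $L$ is large. The sequence of Theorem~\ref{t:sharp}(b) is then admissible and has maximal $L^{p_c}$ growth. By Theorem~\ref{t:main}, it satisfies $\|u_j\|_p=o(\lambda_j^{\delta(p)})$ for every other $p>2$.
\end{rem}

\end{document}
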